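\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\F}{\mathbb F}
\newcommand{\cM}{\mathcal M}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\sm}{\setminus}

\title{Excluding a Planar Graph from $\sigma$-Symmetric Matrices\\
and Applications to Well-Quasi-Ordering}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kant\'e proved that $\sigma$-symmetric matrices of bounded rank-width over a finite field are well-quasi-ordered by principal submatrices of Schur complements. We replace the bound on the rank-width by the exclusion of one planar graph: an infinite sequence of such matrices, of arbitrary rank-width, either has a comparable pair or eventually contains every planar graph. This follows from a grid theorem, valid over every finite field: a $\sigma$-symmetric matrix of large enough rank-width has the fundamental matrix of any given planar graph as a minor. The binary case proves Oum's conjecture that graphs excluding a bipartite circle graph as a pivot-minor have bounded rank-width. We obtain the same conclusion for directed graphs and for representable delta-matroids.

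\medskip\noindent
\emph{Key words:} rank-width; sigma-symmetry; well-quasi-ordering; grid theorem; pivot-minor; principal pivot transform.
\end{abstract}

\section{Introduction}

\emph{Rank-width} \cite{OS} plays for dense graphs the role of tree-width, and \emph{pivot-minors} play the role of minors. It is an open problem whether graphs are well-quasi-ordered by pivot-minors; a positive answer would contain the Graph Minor Theorem \cite{RS20}. Well-quasi-ordering under a bound on the width was proved for graph minors by Robertson and Seymour \cite{RS4}, for matroids over a finite field by Geelen, Gerards and Whittle \cite{GGW02}, and for pivot-minors and (skew) symmetric matrices by Oum \cite{O08,O12}. Kant\'e \cite{K} extended these results to \emph{$\sigma$-symmetric matrices}, which also encode directed graphs.

For graph minors, the step that followed bounded width was the grid theorem \cite{RS5}. It turns the hypothesis on the width into the exclusion of a single planar graph. The following analogues are known.
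\begin{enumerate}
\item Geelen, Gerards and Whittle \cite{GGW07} proved it for matroids representable over a finite field.
\item Oum \cite{O09} conjectured that graphs excluding a bipartite circle graph as a pivot-minor have bounded rank-width. He proved this for line graphs and circle graphs. For bipartite graphs it is the binary case of \cite{GGW07}.
\item Geelen, Kwon, McCarty and Wollan \cite{GKMW} proved the grid theorem for vertex-minors. It is implied by Oum's conjecture, but they point out that their main lemma fails for pivot-minors. Choi and Oum \cite{CO} recently obtained its counterpart for linear rank-width.
\end{enumerate}
To our knowledge Oum's conjecture has remained open.

We prove the grid theorem for $\sigma$-symmetric matrices over all finite fields (Theorem~\ref{grid}), and with it Oum's conjecture. It gives a strengthening of Kant\'e's theorem that has no hypothesis on the width (Theorem~\ref{wqo}): \emph{in an infinite sequence without a comparable pair, each planar graph is contained in all but finitely many terms}. In particular, every antichain with a planar member is finite. We do not prove well-quasi-ordering for all $\sigma$-symmetric matrices.

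The proof uses the linear codes obtained by choosing one of two directions at each vertex of a lagrangian chain-group. Their matroids are the transverse matroids familiar from the theory of multimatroids \cite{B,BT}. There are three steps.
\begin{itemize}
\item[(i)] A large grid in such a code yields a planar minor of the matrix. So if a planar graph is excluded, all these codes are sparse, by \cite{GW}.
\item[(ii)] Sparseness implies that, among many rows, some have differences whose supports can be avoided by a large part of a given linkage. This replaces the lemma of \cite{GKMW} that fails for pivot-minors.
\item[(iii)] If the rank-width is large, we use (ii) to link many pairs of rows to one another. The resulting configuration has a dense code, which contradicts (i).
\end{itemize}
Treating linkages of rapidly decreasing orders one at a time is an idea from the proof of the grid theorem in \cite{DJGT}. Passing to a minimal highly connected example and regularising couplings by Ramsey's theorem follows \cite{GKMW}.

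Section~\ref{s2} fixes notation. Steps (i) and (ii) occupy Sections~\ref{s3} and~\ref{s4}. Step (iii) occupies Sections~\ref{s5} and~\ref{s6}, and the main theorems are at the end of Section~\ref{s6}. Section~\ref{s7} treats graphs and delta-matroids.

\section{Preliminaries}\label{s2}

Throughout, $\F$ is a finite field with $q$ elements. We write $X+v$ and $X-v$ for $X\cup\{v\}$ and $X\sm\{v\}$. Vectors multiply matrices from the left.

\subsection{Matrices and Rank-Width}

A \emph{sesqui-morphism} is a map $\sigma(a)=s\bar a$, where $a\mapsto\bar a$ is an automorphism of $\F$ of order at most two and $s\bar s=1$. For $\epsilon:V\to\{\pm1\}$, a $(V,V)$-matrix $M$ is \emph{$(\sigma,\epsilon)$-symmetric} if $\epsilon(x)M[x,y]=\epsilon(y)\sigma(M[y,x])$ for all $x,y$. It is \emph{$\sigma$-symmetric} if this holds with $\epsilon=1$. We call the elements of $V$ \emph{vertices} and write $M[X]$ for $M[X,X]$.

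Put $\lambda(X)=\rk M[X,V\sm X]$. A \emph{layout} is a cubic tree whose leaves are the vertices. Its width is the largest $\lambda(X)$ over the sets $X$ cut off by an edge. The \emph{rank-width} of $M$ is the least width of a layout.

If $M=\left(\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\right)$ with $A=M[X]$ non-singular, the \emph{Schur complement} is $M/A=D-CA^{-1}B$, and the \emph{pivot on $X$} is
\[
\begin{pmatrix}-sA^{-1}&-sA^{-1}B\\-CA^{-1}&M/A\end{pmatrix}.
\]
A \emph{scaling} multiplies a row by some $a\ne0$ and the corresponding column by $\bar a$. A \emph{minor} of $M$ is, up to isomorphism, a principal submatrix of a matrix obtained by pivots, scalings and sign changes of rows and columns. These are the $\sigma$-loop-pivot-minors of \cite{K}. We let $I_Z$ be the diagonal matrix with $-1$ on $Z$ and $1$ elsewhere.

\begin{thm}[\cite{K}]\label{kante}
Let $M_1,M_2,\dots$ be $(\sigma_i,\epsilon_i)$-symmetric matrices over $\F$ of bounded rank-width. There are $i<j$ such that $M_i$ is isomorphic to $(M_j/M_j[A])[V']\cdot I_Z$ for some $A$, $V'$ and $Z$.
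\end{thm}

Let $T$ be a maximal forest of an oriented graph $G$, and let $N$ be the $(T,E(G)\sm T)$-matrix of signed fundamental cuts. We call $\left(\begin{smallmatrix}0&N\\\sigma(N)^t&0\end{smallmatrix}\right)$ a \emph{fundamental matrix} of $G$, and we call it \emph{planar} if $G$ is planar. Any two fundamental matrices of $G$ are minors of each other.

Multiplying the rows of a $(\sigma,\epsilon)$-symmetric matrix by $\epsilon$ makes it $\sigma$-symmetric. So, until the main theorems, $\sigma$ is fixed and all square matrices indexed by vertices are $\sigma$-symmetric.

\subsection{Chain Groups and Connectivity}

We recall the framework of \cite{O12} and \cite[Sections 3 and 4]{K}. Give the plane $\F\alpha\oplus\F\beta$ the form $\langle a\alpha+b\beta,c\alpha+d\beta\rangle=a\bar d-sb\bar c$. A \emph{chain} is a map from $V$ to this plane, and the form extends to chains by summation. A \emph{lagrangian chain-group} is a space $L$ of chains with $L=L^\perp$. An example is the span $L(M)$ of the chains $\beta_x+\sum_yM[x,y]\alpha_y$ for $x\in V$.

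To \emph{delete} $v$, keep the chains with $f(v)\in\F\alpha$ and forget $v$. To \emph{contract} $v$, do the same with $\F\beta$. These operations commute and give lagrangian chain-groups $L\sm v$ and $L/v$. Deletion in $L(M)$ removes a row and a column of $M$.

A \emph{transversal} is a map $\tau:V\to\{\alpha,\beta\}$. Let $L_\tau$ consist of the $f\in L$ with $f(v)\in\F\tau(v)$ for all $v$. We call $\tau$ \emph{eulerian} if $L_\tau=0$, and every $L$ has an eulerian transversal. If $\tau$ is eulerian, replacing the basis $\alpha,\beta$ by $\beta,-s\alpha$ on $\tau^{-1}(\beta)$ turns $L$ into $L(M')$ for a matrix $M'$, which is said to \emph{represent} $L$. If $L=L(M)$, then $M'$ is the pivot of $M$ on $\tau^{-1}(\beta)$. A matrix representing a minor of $L(M)$ is a minor of $M$.

If $L_X$ is the space of chains of $L$ supported in $X$, then $\lambda(X)=|X|-\dim L_X$. This function is symmetric, submodular and invariant under pivots. Removing a vertex lowers each of its values by $0$ or $1$. For disjoint $A$ and $B$, let $\kappa(A,B)$ be the minimum of $\lambda(X)$ over $A\subseteq X\subseteq V\sm B$.

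Contract a set $Y$ disjoint from $A\cup B$ in $L(M)$, and delete all other vertices outside $A\cup B$. In the resulting minor, $\lambda(A)$ equals
\begin{equation}\label{rho}
\rho(Y)=\rk M[A\cup Y,B\cup Y]-\rk M[Y,A\cup B\cup Y].
\end{equation}
Indeed, the chains of the minor supported in $A$ come from the left kernel of the first matrix, and the left kernel of the second gives the zero chain.

The next lemma is the Bixby--Coullard inequality and Tutte's linking theorem in the form given by Oum \cite{O05,O12}.

\begin{lem}\label{bc}
For $X,Y\subseteq V-v$,
\[
\lambda_{L\sm v}(X)+\lambda_{L/v}(Y)\ge\lambda(X\cap Y)+\lambda((X\cup Y)+v)-1 .
\]
Hence, for $v\notin A\cup B$, deletion or contraction of $v$ preserves $\kappa(A,B)$.
\end{lem}
\begin{proof}
The spaces $\{f\in L_{X+v}:f(v)\in\F\alpha\}$ and $\{f\in L_{Y+v}:f(v)\in\F\beta\}$ map onto $(L\sm v)_X$ and $(L/v)_Y$. They meet in $L_{X\cap Y}$ and lie in $L_{(X\cup Y)+v}$. Comparing dimensions gives the inequality. If both operations lowered $\kappa(A,B)$, it would give $2\kappa-2\ge2\kappa-1$.
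\end{proof}

\begin{lem}\label{link}
Suppose $\kappa(A,B)\ge2k$. After a pivot on a set disjoint from $A\cup B$, there are $k$-sets $A'\subseteq A$ and $B'\subseteq B$ such that either
\begin{enumerate}
\item[(i)] $M[A',B']$ is non-singular, or
\item[(ii)] for some $k$-set $Z$ disjoint from $A\cup B$, we have $M[Z]=0$, and both $M[Z,A']$ and $M[Z,B']$ are non-singular.
\end{enumerate}
In both cases $\kappa(A',B')=k$ after the deletion of $(A\cup B)\sm(A'\cup B')$.
\end{lem}
\begin{proof}
By Lemma~\ref{bc}, some $Y$ has $\rho(Y)\ge2k$. After pivoting on a largest non-singular principal submatrix of $M[Y]$, we may assume $M[Y]=0$. Then \eqref{rho} gives
\[
2k\le\rk M[A,B]+\bigl(\rk M[Y,A]+\rk M[Y,B]-\rk M[Y,A\cup B]\bigr).
\]
If (i) fails, the column spaces of $M[Y,A]$ and $M[Y,B]$ therefore share a $k$-dimensional subspace. Choosing a $k$-set $Z\subseteq Y$ on which this subspace projects bijectively gives (ii). The last assertion follows from \eqref{rho}.
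\end{proof}

\section{Transverse Codes and Planar Minors}\label{s3}

A \emph{code} is a subspace of $\F^V$. Its \emph{columns} are its coordinate functionals, and they define its matroid. Its minors are obtained by \emph{puncturing}, which forgets a coordinate, and \emph{shortening}, which first requires that coordinate to vanish.

We view the spaces $L_\tau$ as codes and call them \emph{transverse codes}. For $L=L(M)$ and $Y=\tau^{-1}(\beta)$, this code is
\[
C(M,Y)=\{(a,\,aM[Y,V\sm Y]):a\in\F^Y,\ aM[Y]=0\}.
\]

Removing $v$ from $L$ in the direction $\tau(v)$ punctures $L_\tau$. If some codeword is non-zero at $v$, removal in the other direction shortens $L_\tau$. This is because a chain of $L$ that follows $\tau$ off $v$ is orthogonal to that codeword, and so follows $\tau$ at $v$ too. If all codewords vanish at $v$, shortening and puncturing agree. Thus the minors of the transverse codes of $L$ are exactly the transverse codes of the minors of $L$.

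\begin{prop}\label{clean}
For each planar graph $G$ there is $n$ with the following property. If the matroid of a transverse code of $M$ has the cycle matroid of the $n\times n$ grid as a minor, then $M$ has a fundamental matrix of $G$ as a minor.
\end{prop}
\begin{proof}
Pass to a minor $L$ with a transverse code that represents the grid. Graphic matroids are uniquely representable \cite{BL}. So, after scaling and interchanging directions, the chains of $L$ of the form $a\alpha$ are those with $a$ in the cut space. As $L=L^\perp$, the $\beta$-parts of the chains of $L$ form the cycle space. For $x,y$ in the cycle space define
\[
B(x,y)=\sum_ea_e\bar y_e,\qquad\text{where }a\alpha+x\beta\in L .
\]
This is a well-defined sesquilinear form.

Deleting the edges outside a subgraph $H$ restricts $B$ to the cycle space of $H$. If this restriction is zero, the resulting chain-group is the direct sum of the cut space of $H$, in direction $\alpha$, and its cycle space, in direction $\beta$. It is represented by a fundamental matrix of $H$, and deletion and contraction act on it as they do on $H$. Fix a connected planar graph $H_0$ of maximum degree three with a $G$-minor. It suffices to find a subdivision of $H_0$ on whose cycle space $B$ vanishes.

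Identify a rectangle with its anticlockwise boundary. By the product Ramsey theorem we can keep many horizontal and vertical lines so that, for rectangles bounded by these lines, $B(R,R')$ depends only on the relative order of their sides. Suppose that $R$ is disjoint from $R'$ or lies in its interior. A suitable pair in this position allows $R$ to be cut into two rectangles, each in the same position relative to $R'$. So $B(R,R')=2B(R,R')$, that is, $B(R,R')=0$.

Group the cells in pairs to form the bricks of a wall, which is a portion of the hexagonal lattice. Then $B(b,b')=0$ for distinct non-adjacent bricks, and $\sum_{b'}B(b,b')=0$ for bricks $b$ away from the border. Give a directed edge of the lattice the weight $B(b,b')$, where $b$ is on its left and $b'$ on its right. The weight depends only on which of the six directions the edge has.

Consider a subdivision of $H_0$ in the interior of the wall, and two of its bounded faces $\Phi,\Phi'$. If $\Phi\ne\Phi'$, then $B(\Phi,\Phi')$ is the total weight of their common boundary. Also $B(\Phi,\Phi)$ is minus the total weight of the boundary of $\Phi$. So it suffices that each subdividing path use each direction a multiple of $q$ times. We arrange this by dilation; compare \cite{T}.

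Colour the hexagonal lattice black and white. The black vertices form a triangular lattice, and the white ones are the centres of its upward triangles. Subdivisions of $H_0$ with all original vertices black correspond to subdivisions in the triangular lattice that use at most one side of each upward triangle. Take any such subdivision and dilate it by $q$. The condition on upward triangles persists, and each step is now repeated $q$ times.
\end{proof}

From now on we fix a planar graph $G$ and let $\cM$ be the class of matrices that have no fundamental matrix of $G$ as a minor. Let $n_0\ge2$ be given by Proposition~\ref{clean}.

Geelen and Whittle \cite{GW} proved that a simple $\F$-representable matroid with no $M(K_n)$-minor has at most $c(\F,n)$ times as many elements as its rank. A large complete graph contains both the $n_0\times n_0$ grid and its planar dual. So there is an integer $c\ge1$ with the following property.
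\begin{quote}
(D) If $C$ or $C^\perp$ is a minor of a transverse code of a member of $\cM$, then $C$ has at most $c\dim C$ distinct non-zero columns.
\end{quote}

\section{Rerouting a Linkage}\label{s4}

\subsection{Word Matrices}

Let $W$ be a vector space of dimension $2k$ with sesquilinear forms $\varphi$ and $[\cdot,\cdot]$. Orthogonality refers to $[\cdot,\cdot]$, and we assume that it is a symmetric relation. A \emph{word matrix} has a linearly ordered vertex set $U$, \emph{letters} $p_e\in W$ with $[p_e,p_e]=0$ for $e\in U$, and entries
\begin{equation}\label{word}
M[e,f]=\begin{cases}\varphi(p_e,p_f)+[p_e,p_f]&\text{if }e<f,\\ \varphi(p_e,p_f)&\text{if }e\ge f.\end{cases}
\end{equation}
Each subset of $U$ spells a word, and we call this a subword of $U$. We regard a set of letters as a graph in which two letters are adjacent if they are not orthogonal.

For $Y\subseteq U$ and $a\in\F^Y$ put $w(a)=\sum_ea_ep_e$ and $w_f(a)=\sum_{e<f}a_ep_e$. Then
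\[
(aM)[f]=\varphi(w(a),p_f)+[w_f(a),p_f].
\]
Call $a$ \emph{admissible} if $[w_f(a),p_f]=0$ for all $f\in Y$, and \emph{closed} if moreover $w(a)=0$. A closed vector gives a codeword of $C(M,Y)$, whose coordinate at $f\notin Y$ is $[w_f(a),p_f]$.

Let $S(Y)=\{w(a):a\text{ admissible}\}$. This space depends only on the word spelt by $Y$, and it has the following properties.
\begin{itemize}
\item[(S1)] $S(up)=(S(u)\cap p^\perp)+\F p$ for a word $u$ and a letter $p$.
\item[(S2)] $\dim S(uu')\le\dim S(u)+\dim S(u')$.
\item[(S3)] If $Y$ is partitioned into sets $Y_j$, and letters from different parts are orthogonal, then $S(Y)=\sum_jS(Y_j)$.
\end{itemize}
For (S2), restrict an admissible vector to $u$. If this restriction has $w=0$, the restriction to $u'$ is admissible. The other two properties are immediate.

The \emph{rank on $S$} of a set of letters is the rank of the functionals $[\cdot,p]$, for $p$ in the set, restricted to the subspace $S$.

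\begin{lem}\label{read}
There is $d_0\ge1$, and for each $k$ there is $\ell$, such that the following holds. Let $M\in\cM$ be a word matrix, and let $P$ be a connected set of letters such that every word of length $\ell$ over $P$ is a subword of $U$. Then $P$ has rank at most $d_0$ on $S(u)$, for every word $u$ over $P$.
\end{lem}
\begin{proof}
By (S1), each space $S(u)$ arises from a word whose length is bounded in terms of $k$. So the words used below have bounded length, and we let $\ell$ be such a bound. Put $n=n_0$ and $m=2c+2$.

\emph{Claim 1. $P$ has no induced path $p_1,\dots,p_{2n-1}$.}
Otherwise let $Q$ list the odd letters of the path and $Q'$ the even ones. Consider the word $(QQ')^nQ$, and let $Y$ consist of the copies of $Q$. For odd $i$ and $1\le t\le n$, let $g_{it}$ be the $t$-th occurrence of $p_i$ minus the next one. It is closed. Outside $Y$, its codeword is non-zero exactly at the $t$-th occurrences of $p_{i-1}$ and $p_{i+1}$, where these letters exist.

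Modulo the $g_{it}$, any codeword of $C(M,Y)$ has its $Y$-part in the last copy of $Q$. Its coordinates on the copies of $Q'$ then do not depend on $t$. The matrix $([p_i,p_j])$, with $i$ odd and $j$ even, has independent columns. So these coordinates can be cancelled by a combination of the vectors $\sum_tg_{it}$.

Hence, after puncturing the first and last copies of $Q$, the code is spanned by the $g_{it}$. Up to scaling rows and columns, these form the signed incidence matrix of the $n\times n$ grid. This contradicts the choice of $n_0$.

\emph{Claim 2. The neighbours of a letter $p_0$ have rank less than $m$ on every $S(u)$.}
Otherwise some neighbours $p_1,\dots,p_{m-1}$ give distinct functionals on $S(u)\cap p_0^\perp$. Take $N>2|u|$, let $u^{\rm rev}$ be the reverse of $u$, and consider
\[
u\,(p_0p_1\cdots p_{m-1})^N\,p_0\,u^{\rm rev}.
\]
Let $Y$ consist of $u$, $u^{\rm rev}$ and the displayed copies of $p_0$. Then $\dim C(M,Y)\le|Y|\le2N$.

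For $w\in S(u)\cap p_0^\perp$, take an admissible vector on $u$ with sum $w$, together with its negative mirror image on $u^{\rm rev}$. This is a closed vector, and its coordinate at each displayed $p_i$ with $i\ge1$ is $[w,p_i]$. The difference of two consecutive displayed copies of $p_0$ is also closed. Outside $Y$, its codeword is non-zero exactly on the vertices between them. So there are $(m-1)N>2cN$ distinct non-zero columns, contrary to (D).

Now fix a letter, let $P_j$ be the ball of radius $j$ around it, and let $r_j$ be the largest rank of $P_j$ on any $S(u)$. Then $r_0\le1$. Some set $Z\subseteq P_{j+1}\sm P_j$ of size at least $r_{j+1}-r_j$ is independent on some $S(u)$. By Claim 2, each letter has fewer than $m$ neighbours in $Z$. So $Z$ contains a stable set $I$ with $|I|\ge|Z|/m$.

The span of $I$ is $S(u')$, where $u'$ lists $I$. The matrix $([p,p'])$, with $p\in I$ and $p'\in P_j$, has no zero row and has fewer than $m$ non-zero entries in each column. So $r_j\ge|I|/m$, and therefore $r_{j+1}\le(m^2+1)r_j$. By Claim 1 we may take $d_0=(m^2+1)^{2n}$.
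\end{proof}

\subsection{Avoiding Differences of Rows}

For $R\supseteq A\cup B$, let $\kappa_R(A,B)$ be the value of $\kappa(A,B)$ after the deletion of $R\sm(A\cup B)$. It does not decrease when $R$ shrinks or when $A$ and $B$ grow. It is unchanged by pivots on sets disjoint from $R$.

For a set $X$ of vertices, let $D(X)$ be the set of $v$ such that $M[x,v]$ is not constant for $x\in X$. A pivot on a set disjoint from $X\cup D(X)$ does not change the differences between the rows of $X$.

The point of the next proposition is that $d$ does not depend on $k$.

\begin{prop}\label{light}
There is $d$ such that for all $k$ and $n$ there is $N$ with the following property. Let $M\in\cM$, and let $A,B,X$ be disjoint subsets of $R$ with $\kappa_R(A,B)\ge2k$ and $|X|\ge N$. Then there is an $n$-set $X'\subseteq X$ such that, with $D=D(X')$,
\[
\kappa_{R\cup D}(A\sm D,B\sm D)\ge k-d .
\]
\end{prop}
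\begin{proof}
Put $d_1=3c+1$ and $d=d_0d_1$. In this proof, ``bounded'' means bounded in terms of $k$.

\emph{Step 1: a word matrix.}
By Lemma~\ref{link} we may assume $|A|=|B|=\kappa_R(A,B)=k$. Delete $R\sm(A\cup B\cup X)$. Then delete vertices outside $R$ for as long as this keeps $\kappa_R(A,B)=k$, and let $U$ be the set of remaining vertices outside $R$. Put $L=L(M)\sm X$. In $L$, deleting any $e\in U$ lowers $\kappa(A,B)$.

Consider the sets $Z$ with $B\subseteq Z\subseteq B\cup U$ and $\lambda_L(Z)=k$. By submodularity they form a lattice, which contains $B$ and $B\cup U$. For each $e\in U$ it contains two sets that differ only in $e$, because deleting $e$ lowers $\kappa(A,B)$. Hence consecutive members of a maximal chain differ in one vertex. This orders $U$ so that $B$ together with any initial segment has $\lambda_L=k$.

By Lemma~\ref{bc}, $\lambda(A)=k$ in $L/U$. Extend an eulerian transversal of $L/U$ by $\beta$ on $U$ and $\alpha$ on $X$. The result is eulerian for $L(M)$. Indeed, a non-zero chain following it would vanish on $A\cup B$ and be non-zero at some $e\in U$. Deleting and contracting $e$ would then have the same effect on $L/(U-e)$, whereas only contraction preserves $\kappa(A,B)$.

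Let $M'$ be the corresponding pivot of $M$. On $U$, deletion and contraction are interchanged in $M'$. In particular, $M'[A,B]$ is non-singular. Put $p_e=M'[e,A\cup B]\in W=\F^{A\cup B}$. The expression
\[
\varphi(p_e,p_f)=M'[e,B]\,M'[A,B]^{-1}M'[A,f]
\]
defines a sesquilinear form on $W$. Put $[p,p']=\sigma(\varphi(p',p))-\varphi(p,p')$.

The cuts of rank $k$ give $M'[e,f]=\varphi(p_e,p_f)$ for $e>f$. The same holds for $e=f$. Otherwise \eqref{rho}, applied to $M'$, would give $\rho(\{e\})=k$, although deleting $e$ from $L$ lowers $\kappa(A,B)$. So $M'[U]$ is a word matrix.

For $Y\subseteq U$, let $H$ be the $(Y,Y)$-matrix with entries $[p_e,p_f]$ for $e<f$ and $0$ elsewhere. Let $\Pi$ be the matrix with rows $p_e$, for $e\in Y$. By \eqref{rho},
\begin{equation}\label{drop}
\rho(Y)=k+\rk H-\rk(\Pi\mid H)=k-\dim S(Y).
\end{equation}
Thus deleting $Y$ from $L$ leaves $\kappa(A,B)\ge k-\dim S(Y)$.

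Finally, \emph{no non-zero vector of $\F^U$ is closed}. Such a vector would give a non-zero chain of $L(M\sm X)$ lying everywhere in the direction $\alpha$. In particular, between two occurrences of a letter there is a letter not orthogonal to it.

\emph{Step 2: cutting $U$ into pieces.}
Let $\ell$ be as in Lemma~\ref{read}. Call an interval of $U$ \emph{rich} if it contains as a subword every word of length $\ell$ over its own alphabet. We can cut $U$ into a bounded number of rich intervals and single vertices. To see this, repeatedly cut off the shortest initial segment that contains the whole alphabet. If this succeeds $\ell$ times, the word is rich. Otherwise it consists of fewer than $\ell$ single vertices and at most $\ell$ intervals with smaller alphabets, and we use induction.

Let $I$ be one of the rich intervals, with alphabet $P$. Call a subinterval $J$ \emph{bad} if $S(J)$ contains a non-zero vector orthogonal to $P$. There cannot be $2k+1$ disjoint bad subintervals, since a linear dependence among their vectors would give a non-zero closed vector on $U$. By cutting off shortest bad initial segments, we divide $I$ into at most $2k$ single vertices and at most $2k+1$ intervals $J$ that are not bad. Split each such $J$ according to the connected components of $P$.

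The resulting sets and all the single vertices are the \emph{pieces}. Their number is bounded. Let $Y\subseteq J$ be the piece belonging to a component $P_1$. Then $S(Y)\subseteq S(J)$, and $S(Y)$ is orthogonal to the other components. So no non-zero vector of $S(Y)$ is orthogonal to $P_1$, and Lemma~\ref{read} gives $\dim S(Y)\le d_0$. By (S2) and (S3), a union of $j$ pieces has $\dim S\le jd_0$.

For a piece $Y$ and $e\in Y$, the row $M'[e,A\cup B\cup(U\sm Y)]$ is a linear function of $p_e$. These rows therefore have rank at most $2k$.

\emph{Step 3: choosing the rows.}
By Ramsey's theorem, $X$ has a large subset $X_1$ with two properties. Its rows in $M$ agree on $A\cup B$. On each piece, and in each of $M$ and $M'$, its rows are either all equal or pairwise distinct. Call a piece \emph{active} if the rows are distinct on it in $M$.

If fewer than $d_1$ pieces are active, then any $n$-subset $X'$ of $X_1$ works by \eqref{drop}, since $D(X')\cap U$ lies in the union of the active pieces.

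So suppose that $Y_1,\dots,Y_{d_1}$ are active. The rows of $X_1$ are distinct on each $Y_j$ in $M'$ as well. Indeed, after the deletion of $X\sm X_1$, we have $\lambda(Y_j)\ge\log_q|X_1|$ when computed in $M$. Equal rows in $M'$ would give $\lambda(Y_j)\le2k+1$.

We now work in $M'$. For $t=1,2,\dots$, choose distinct $x_t,x'_t\in X_1$ whose rows agree on all previously chosen vertices $e_{t'j}$. Then choose $e_{tj}\in Y_j$, for $1\le j\le d_1$, on which these two rows differ. By the pigeonhole principle we can keep $h=2k+d_1^2+d_1$ values of $t$ for which the letter of $e_{tj}$ depends only on $j$. Let $E$ be the set of the corresponding $hd_1$ vertices $e_{tj}$.

Let $T$ contain $A\cup B$ and the corresponding $x_t,x_t'$. If two indices $j$ have the same letter, their pieces lie in disjoint intervals. In that case add to $T$ a vertex that lies between the two groups of chosen vertices and whose letter is not orthogonal to theirs. It exists by the end of Step 1.

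The rows of $M'[E,T]$ are non-zero and distinct. The pairs $x_t,x_t'$ distinguish different $t$, and the rest of $T$ distinguishes different $j$. The entry $M'[e_{tj},e_{t'j'}]$ depends only on $j$ and $j'$, so
\[
\rk M'[E,E\cup T]\le d_1+|T|\le3h .
\]
The left kernel of this matrix is a minor of $C(M',E)$. Its dual has dimension at most $3h$ and has $hd_1>3ch$ distinct non-zero columns. This contradicts (D).
\end{proof}

\section{Arrays in Matrices of Large Rank-Width}\label{s5}

\subsection{Connectivity and Distant Rows}

The following is the argument of Geelen, Gerards, Robertson and Whittle \cite{GGRW}; see also \cite{O05}. Put $g(0)=0$ and $g(j+1)=6g(j)+1$.

\begin{lem}\label{conn}
Let $M$ have rank-width greater than $k$, and let all its minors with fewer vertices have rank-width at most $k$. If $\lambda(X)<j\le k+1$, then $|X|\le g(j)$ or $|V\sm X|\le g(j)$.
\end{lem}
\begin{proof}
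For a partition $(A,B)$, call $B$ \emph{$k$-branched} if there is a layout of width at most $k$ in which $A$ is treated as one leaf. We use the following lemma of \cite{GGRW}. If a symmetric submodular function has a layout of width at most $k$, if $\lambda(A)\le k$, and if $B$ is not $k$-branched, then $A$ splits into three possibly empty sets, each with $\lambda<\lambda(A)$.

Assume the assertion for some $j\le k$. Suppose that $(A,B)$ is a partition with $\lambda(A)=j$ and $|A|,|B|>6g(j)+1$. One side, say $B$, is not $k$-branched. Take $e\in A$.

For one of $L'=L\sm e$ and $L'=L/e$, every partition with $\lambda_{L'}<j$ has a side of size at most $2g(j)$. Otherwise take counterexamples $(X,X')$ and $(Y,Y')$ for the two minors. By Lemma~\ref{bc} and induction, one of $X\cap Y$ and $X'\cap Y'$ has size at most $g(j)$. The same holds for $X\cap Y'$ and $X'\cap Y$. Then one of $X,X',Y,Y'$ has size at most $2g(j)$, a contradiction.

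It follows that $\lambda_{L'}(B)=j$, and that every partition of $A-e$ into three sets has a part with $\lambda_{L'}\ge j$. By the quoted lemma, $B$ is $k$-branched in $L'$. But $\lambda_{L'}(B)=\lambda_L(B)$ gives $L'_B=L_B$, so the two functions agree on all subsets of $B$. Thus $B$ is $k$-branched in $L$, a contradiction.
\end{proof}

\begin{lem}\label{far}
For all $m$ and $N$, every matrix of sufficiently large rank-width has a pivot with $N$ rows, any two of which differ in at least $m$ places.
\end{lem}
\begin{proof}
If $M$ itself has no such rows, there are fewer than $N$ rows, called centres, such that every row differs from one of them in fewer than $m$ places. Replace each row by its centre to get an array of scalars $M_0$ of rank less than $N$. Partition $V$ into at most $Nq^N$ classes so that $M_0$ is constant on every product of two classes.

Delete the classes with fewer than $2m$ vertices. Now $M_0$ is $\sigma$-symmetric. Otherwise some classes $P,Q$ would have $M\ne M_0$ at $(x,y)$ or at $(y,x)$ for every $x\in P$ and $y\in Q$, which forces $|P||Q|<m(|P|+|Q|)$.

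The graph of non-zero off-diagonal entries of $M_1=M-M_0$ has degrees less than $m$. It has a very large component, since otherwise $M$ has bounded rank-width. So it has a very long induced path.

The determinants of the initial segments of a path satisfy a three-term recurrence, and no two consecutive ones vanish. We can therefore choose many disjoint, mutually non-adjacent subpaths, each with at least $2m$ vertices and non-singular in $M_1$. The first row of the inverse of such a tridiagonal matrix has no two consecutive zeros, so it has at least $m$ non-zero entries.

Let $Y$ be the union of these subpaths. Since $M[Y]$ has nullity at most $N$, some $Y'\subseteq Y$ with $|Y\sm Y'|\le N$ has $M[Y']$ non-singular. The product $(M_1[Y]^{-1})[Y']\cdot M[Y']$ differs from the identity by a matrix of rank at most $2N$. Hence
\[
M[Y']^{-1}-(M_1[Y]^{-1})[Y']
\]
has at most $q^{2N}$ distinct rows. Among the subpaths contained in $Y'$, choose $N$ whose first vertices have the same row in this difference. These vertices give the required rows in the pivot on $Y'$.
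\end{proof}

\subsection{Building an Array}

An \emph{array of length $m$} is an infinite $\sigma$-symmetric matrix with distinct vertices
\[
x_t,\qquad y_i,\qquad z^0_{t,i},\dots,z^m_{t,i}\qquad(t,i\in\mathbb Q).
\]
We call $t$ the \emph{height} and $i$ the \emph{position}. The symbols $x,y,z^0,\dots,z^m$ are the \emph{types}, and the $z^j$ are the \emph{cell types}. We impose two conditions.
\begin{itemize}
\item An entry depends only on the types of its two vertices, on the comparison of their heights if both have one, and on the comparison of their positions if both have one.
\item Consecutive types in $x,z^0,\dots,z^m,y$ are \emph{linked}, meaning that the entries between them are not all equal.
\end{itemize}

\begin{prop}\label{array}
If $\cM$ has unbounded rank-width, there is an array of length at most two all of whose finite principal submatrices belong to $\cM$.
\end{prop}
\begin{proof}
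\emph{Step 1: hubs.}
We show that for all $n$ and $k$ some $M\in\cM$ has disjoint pairs of vertices $X_1,\dots,X_{2n}$ with the following property. Put $D_a=D(X_a)$ and $R=\bigcup_a(X_a\cup D_a)$. Let $D_a^\circ$ consist of the vertices of $D_a$ that lie in no other $D_{a'}$ and in no $X_{a'}$. Then for all $a<b$, either
\begin{enumerate}
\item[(a)] some vertex of $D_a\cap D_b$ lies in no third $D_{a'}$ and in no $X_{a'}$, or
\item[(b)] $\kappa_R(D_a^\circ,D_b^\circ)\ge k$.
\end{enumerate}

Choose $N\gg n,k$ and then $j\gg N$. By Lemmas~\ref{conn} and~\ref{far}, some $M\in\cM$ has two properties. First, $\kappa(A,B)\ge j$ whenever $|A|,|B|>g(j)$. Second, there is an ordered $N$-set $X$ whose rows pairwise differ in more than $g(j)+N$ places.

View each increasing $4n$-tuple of $X$ as $2n$ consecutive pairs. Colour it by the set of $(a,b)$ for which (a) or (b) holds, and take a large monochromatic subset. It suffices to find in this subset, for each given $(a,b)$, one tuple for which (a) or (b) holds. Choose $X_a$ and $X_b$ so as to leave three large gaps: before, between and after them.

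If $D_a\cap D_b$ has a vertex outside $X$, choose the other pairs in the gaps so that the two rows of each agree at that vertex. This gives (a). Otherwise $A=D_a\sm X$ and $B=D_b\sm X$ are disjoint, and $\kappa_{X\cup A\cup B}(A,B)\ge j-N$. Apply Proposition~\ref{light} to the three gaps in turn, and choose the other pairs in the resulting subsets. This gives (b), by the monotonicity of $\kappa_R$.

\emph{Step 2: links.}
For each $(a,b)$ with $a\le n<b$ we choose a \emph{link}, which is a tuple of at most five vertices. If (a) holds, the link is a vertex $z$ as in (a).

List the other pairs $(a,b)$. Fix in advance numbers $k_1\gg k_2\gg\dots\gg k_{n^2}\gg1$, and take $k=2k_1$ in Step 1. By Lemma~\ref{link}, the $j$-th pair has \emph{terminal sets} $A_j\subseteq D_a^\circ$ and $B_j\subseteq D_b^\circ$ with $|A_j|=|B_j|=\kappa_R(A_j,B_j)=k_j$. We treat the pairs in order. During the process $R$ grows, terminal sets shrink, and we pivot only on sets disjoint from $R$.

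While treating a pair, we can \emph{protect} a subset of any sufficiently large $X_0\subseteq R$, as follows. Discard from $X_0$ the terminals of all later pairs. Pass to a subset whose rows agree on all vertices of the links already chosen. Apply Proposition~\ref{light} for each later pair in turn, to obtain a subset $X'$ of any prescribed size. Finally add $D(X')$ to $R$ and remove it from the later terminal sets. The differences between the rows of $X'$ never change afterwards.

We protect at most twice for each pair. Each time, a later connectivity $\kappa$ drops to no less than $\lfloor\kappa/2\rfloor-d$. So the $k_j$ can be chosen, from last to first, such that $\kappa_R(A_j,B_j)$ is as large as we need when the $j$-th pair is reached. At that point apply Lemma~\ref{link} with $R\sm(A_j\cup B_j)$ deleted, and perform its pivot on the whole matrix.

In case (i), protect a pair $\{u,u'\}\subseteq A'$. These two rows differ at some $z\in B'$. The link is $(u,u',z)$.

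In case (ii), protect a large set $X'\subseteq A'$. As $M[X',Z]$ has independent rows, $Z'=Z\cap D(X')$ has at least $|X'|-1$ elements. As $M[B',Z']$ has independent columns, there are $|Z'|$ vertices of $B'$ whose rows are distinct on $Z'$. Protect a pair $\{v,v'\}$ among them. These two rows differ at some $z\in Z'$, and some $u,u'\in X'$ also differ at $z$. The link is $(u,u',z,v,v')$.

In both cases the vertices of the link now lie in $R$ and in no later terminal set. So different links are disjoint, and they avoid the pairs $X_a$.

\emph{Step 3: regularising.}
Regard $a$ as a height and $b$ as a position. By the product Ramsey theorem we can keep many heights and positions so that all links are of the same kind, and entries depend only on types and comparisons. Here there are two types for the pairs $X_a$, two for the pairs $X_b$, and at most five for the links.

A link vertex that belongs to $D_a$ belongs to no $D_{a'}$ with $a'\le n$ and $a'\ne a$. So its type is linked to one of the two types of $X_a$. The same holds for $D_b$. The rows $u,u'$ of a link differ at its own vertex $z$ and agree at the vertex $z$ of each earlier link. So the type $z$ is linked to the type $u$ or $u'$, and likewise to $v$ or $v'$ when these are present.

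Keeping one suitable type from each pair, we obtain a finite portion of an array of length $0$, $1$ or $2$. There are only finitely many such arrays, so one of them occurs with arbitrarily large portions.
\end{proof}

\section{Dense Codes in Arrays}\label{s6}

Call an infinite matrix \emph{dense} if the transverse codes of its finite principal submatrices have minors in which the ratio of the number of distinct columns to the dimension is arbitrarily large.

Adding a $\sigma$-symmetric matrix of finite rank $r$ preserves this property. Indeed, the two chain-groups have a common subspace of codimension at most $r$ in each, and hence so do corresponding minors of their transverse codes. The dimension changes by at most $r$, and the number of distinct columns by a factor of at most $q^r$.

\begin{prop}\label{dense}
Every array of length $m\le2$ is dense.
\end{prop}
\begin{proof}
We use induction on $m$. For cell types $a$ and $b$, write the entry between $a_{t,i}$ and $b_{t',i'}$ as $\Phi_{ab}(\sgn(t'-t),\sgn(i'-i))$. Call $a$ \emph{height-active} if it is linked to $x$, or if $\Phi_{ab}(\cdot,\theta)$ is non-constant for some $b$ and some $\theta=\pm1$. Define \emph{position-active} symmetrically, using $y$.

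\emph{Step 1: reductions.}
If $z^j$ is height-active for some $j>0$, there is a shorter array with cell types $z^j,\dots,z^m$. This is clear if $z^j$ is linked to $x$. Otherwise restrict heights and positions to $(0,1)$ and use $b_{t,t+\theta}$ as the new $x_t$.

So we may assume that only $z^0$ is height-active and, symmetrically, that only $z^m$ is position-active. Then $\Phi_{ab}$ is constant off $(0,0)$ whenever $a\ne b$. For $m=2$ this also holds for $a=b=z^1$.

Suppose $m=2$. If $z^0$ and $z^2$ are linked, discard $z^1$. Otherwise subtract the constant values from all entries involving $z^1$, which is a change of rank at most two. Now the row of $z^1_{t,i}$ has non-zero entries at $z^0_{t,i}$ and $z^2_{t,i}$, a diagonal entry, and no other non-zero entries.

If the diagonal entry is non-zero, the Schur complement of the vertices of type $z^1$ is an array of length one. If it is zero, take the Schur complement of the vertices of types $z^0$ and $z^1$. Its effect is to replace each $z^2_{t,i}$ by the combination $z^2_{t,i}-\mu z^0_{t,i}$, where $\mu\ne0$ is chosen to cancel the entry with $z^1_{t,i}$. This combination is linked to both $x$ and $y$, so we get an array of length zero. These operations make sense on finite portions and give minors, so induction applies.

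Hence we may assume $m\le1$. Put $u=z^0$ and $v=z^m$. For a finitely supported vector $g$, we call $(gM)[e]$ the \emph{value of $g$ at $e$}.

\emph{Step 2: loops.}
We construct a sequence of vertices whose types repeat the pattern
\[
(v,u),\ x,\ (u,v),\ y,\ (v,u),\ x,\ (u,v),\ y,\ \dots
\]
Each bracket is a cell, meaning that its vertices share their height and position. If $m=0$, a bracket is a single vertex.

Each $x$ and the two cells next to it take their heights in one interval, and these intervals are disjoint and increasing. If $\Phi_{uu}(\cdot,+)$ is non-constant, omit $x$ and choose the two heights so that the entry between the two vertices of type $u$ differs from $\Phi_{uu}(+,+)$. Otherwise choose the three heights so that both the entry from the first $u$ to $x$ and the entry from $x$ to the second $u$ differ from their values for increasing heights. This is possible because $u$ is linked to $x$; equal and decreasing heights are allowed. Choose positions in the same way around each $y$, using $v$. Make all choices periodically.

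Call the sequence $(e_r)$, where $e_0$ is the vertex of type $u$ in the first cell, and let $a_r$ be the type of $e_r$. Let $\nu(a,b)$ be the entry from type $a$ to type $b$ for increasing coordinates. By the construction and the reductions in Step 1, for $r<r'$ we have
\[
M[e_r,e_{r'}]=\nu(a_r,a_{r'})+\begin{cases}\eta_r&\text{if }r'=r+1,\\0&\text{otherwise,}\end{cases}
\]
where the $\eta_r$ are non-zero and periodic.

Put $\nu^*(a,b)=\sigma(\nu(b,a))$. Extend $\nu$ and $\nu^*$ linearly in the first argument to formal combinations of types. Starting from $(g_0,g_1,c_1)=(0,1,0)$, define scalars $g_r$ and formal combinations $c_r$ by $c_{r+1}=c_r+g_ra_r$ and
\begin{equation}\label{rec}
\nu(c_r,a_r)-\nu^*(c_{r+1},a_r)+\eta_{r-1}g_{r-1}+M[e_r,e_r]g_r+\sigma(\eta_r)g_{r+1}=0 .
\end{equation}
The map $(g_{r-1},g_r,c_r)\mapsto(g_r,g_{r+1},c_{r+1})$ is a bijection of a finite set, and it depends periodically on $r$. So $(g_h,g_{h+1},c_{h+1})=(0,1,0)$ for some $h>1$.

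Let $g=\sum_{0<r<h}g_re_r$. Its coefficients on each type sum to zero. Hence \eqref{rec} says that $g$ has value zero at $e_1,\dots,e_{h-1}$. Its value at $e_0$ is $\sigma(\eta_0)\ne0$. We call $g$, with vertex set $\{e_1,\dots,e_{h-1}\}$, a \emph{height loop}, and we call the height of $e_0$ its \emph{port}. Enclose its heights, including the port, in one interval, and its positions in another. The zero sums give the following.
\begin{itemize}
\item[(L1)] The loop has value zero at its own vertices, and at every vertex whose coordinates avoid the two intervals.
\item[(L2)] If $m=1$, it has value zero at every $u$ whose height avoids the first interval, and at every $v$ whose position avoids the second.
\item[(L3)] It has the same non-zero value at all vertices $u$ whose height is the port and whose position is below the second interval.
\end{itemize}
Interchanging the two coordinates gives \emph{position loops}. They satisfy (L1), (L2) and the analogue of (L3) for $v$.

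Take $n$ copies $G_1,\dots,G_n$ of a height loop, with ports $t_1<\dots<t_n$. Take $n$ copies $G'_1,\dots,G'_n$ of a position loop, with ports $i_1,\dots,i_n$. Place them in pairwise disjoint intervals, so that the $G_a$ have smaller heights and larger positions than the $G'_b$. Let $Y_0$ be the set of their vertices, so $|Y_0|=O(n)$. Write $u_{ab}$ and $v_{ab}$ for the vertices at $(t_a,i_b)$.

\emph{Step 3: a dense code.}
Suppose $m=0$. Every loop gives a codeword of $C(M,Y_0)$. The loops with a non-zero value at $u_{ab}$ are exactly $G_a$ and $G_b'$. So this code has dimension $O(n)$ and at least $n^2$ distinct columns.

Suppose $m=1$. Put $\delta=\Phi_{vv}(0,0)$ and $\gamma=\Phi_{vv}(+,0)$. Recall that the entry between a $v$ and a $u$ is constant, except within a cell, where it differs from this constant.

\emph{Case 1: $\delta\ne\gamma$.}
Then $\delta-\sigma(\gamma)=\sigma(\delta-\gamma)\ne0$. Let $n$ be a multiple of $q(q-1)$, and let $Y$ consist of $Y_0$ and all the $v_{ab}$. For fixed $b$, the vertices $v_{1b},\dots,v_{nb}$ have identical entries with every other vertex of $Y$.

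Let a vector on $Y$ have coefficients $\xi_1,\dots,\xi_n$ on these vertices. Its values at them are all equal exactly when
\[
\xi_{a+1}=\omega\xi_a\quad(1\le a<n),\qquad\omega=\frac{\delta-\gamma}{\delta-\sigma(\gamma)}\ne0 .
\]
It follows that $\dim C(M,Y)\le|Y_0|+n$.

For such a sequence, $\sum_a\xi_a=0$ by the choice of $n$. So $\sum_a\xi_av_{ab}$ has value $(\delta-\sigma(\gamma))\xi_1$ at each $v_{ab}$, and value zero on the rest of $Y$. For a suitable $\xi_1\ne0$, the vector $G'_b+\sum_a\xi_av_{ab}$ therefore gives a codeword. It is non-zero at $u_{ab'}$ exactly when $b'=b$. Each $G_a$ also gives a codeword, which is non-zero at $u_{a'b}$ exactly when $a'=a$. Again there are $n^2$ distinct columns.

\emph{Case 2: $\delta=\gamma$.}
Here we use only the height loops. Give each pair $a<a'$ its own position $i=i(a,a')$, below the positions of all these loops. Let $Y$ consist of the vertices of the loops and all the vertices $v_{t_a,i}$ and $v_{t_{a'},i}$. Each $G_a$ gives a codeword of $C(M,Y)$. So does each $v_{t_a,i}-v_{t_{a'},i}$, and among the vertices of type $u$ this one is non-zero only at $u_{t_a,i}$ and $u_{t_{a'},i}$.

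For each pair $a<a'$, shorten the code at $u_{t_{a'},i}$ and at three vertices of type $y$: one at position $i$, one just below and one just above. Consider a word of the shortened code that vanishes on the loop vertices. Since $v$ is linked to $y$, the three conditions at $y$ force the two coefficients at position $i$ to sum to zero. The condition at $u_{t_{a'},i}$ then forces both to vanish. So the shortened code has dimension $O(n)$.

On the other hand, any combination $\sum_a\xi_aG_a$ can be corrected by multiples of the differences $v_{t_a,i}-v_{t_{a'},i}$ to give a word of the shortened code. Its coordinate at $u_{t_a,i(a,a')}$ is then $\sigma(\eta_0)(\xi_a+\xi_{a'})$. So there are at least $\binom n2$ distinct columns.
\end{proof}

We can now prove the two main results.

\begin{thm}\label{grid}
For every finite field $\F$ and every planar graph $G$ there is $k$ such that every $(\sigma,\epsilon)$-symmetric matrix over $\F$ of rank-width greater than $k$ has a fundamental matrix of $G$ as a minor.
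\end{thm}
\begin{proof}
There are finitely many sesqui-morphisms, so we may fix $\sigma$ and take $\epsilon=1$. If $\cM$ had unbounded rank-width, Propositions~\ref{array} and~\ref{dense} would contradict (D).
\end{proof}

\begin{thm}\label{wqo}
Let $M_1,M_2,\dots$ be any infinite sequence of $(\sigma_i,\epsilon_i)$-symmetric matrices over a finite field. Then at least one of the following holds.
\begin{enumerate}
\item[(i)] There are $i<j$ such that $M_i$ is isomorphic to $(M_j/M_j[A])[V']\cdot I_Z$ for some $A$, $V'$ and $Z$.
\item[(ii)] For every planar graph $G$, all but finitely many $M_j$ have a fundamental matrix of $G$ as a minor.
\end{enumerate}
\end{thm}
\begin{proof}
If (ii) fails, an infinite subsequence has bounded rank-width by Theorem~\ref{grid}. Apply Theorem~\ref{kante} to it.
\end{proof}

The cut-rank function of a fundamental matrix of $G$ is the connectivity function of the cycle matroid of $G$. So planar matrices have unbounded rank-width, and (ii) is impossible under the hypothesis of Theorem~\ref{kante}. For the same reason, planarity cannot be dropped from Theorem~\ref{grid}.

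\begin{cor}\label{anti}
Fix $\F$ and $\sigma$, and order the $\sigma$-symmetric matrices by minors.
\begin{enumerate}
\item A minor-closed class has bounded rank-width if and only if it omits some planar matrix.
\item If some term of an infinite sequence is planar, there are $i<j$ such that $M_i$ is a minor of $M_j$. In particular, every antichain with a planar member is finite.
\item A minor-closed class that omits a planar matrix has finitely many excluded minors.
\end{enumerate}
\end{cor}
\begin{proof}
The first assertion follows from Theorem~\ref{grid} and the remark above. For the second, either outcome of Theorem~\ref{wqo} gives such a pair. For the third, some excluded minor is a minor of the omitted planar matrix. The excluded minors with more vertices than that matrix cannot contain it, so they have bounded rank-width. By Theorem~\ref{kante} there are finitely many of them.
\end{proof}

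\section{Applications to Graphs and Delta-Matroids}\label{s7}

\subsection{Undirected and Directed Graphs}

The adjacency matrix of a simple graph is a symmetric matrix over $\F_2$ with zero diagonal. Its minors are the adjacency matrices of the pivot-minors of the graph. By de Fraysseix \cite{dF}, the bipartite circle graphs are the fundamental graphs of planar graphs. Theorem~\ref{grid} therefore gives Oum's conjecture.

\begin{cor}\label{oum}
For every bipartite circle graph $H$ there is $k$ such that every graph of rank-width greater than $k$ has a pivot-minor isomorphic to $H$. Consequently, the graphs with no pivot-minor isomorphic to $H$ are well-quasi-ordered by pivot-minors.
\end{cor}

As explained in \cite{GKMW}, the first assertion implies the grid theorems for minors and for vertex-minors.

A directed graph is encoded in \cite{KR,K} by a Hermitian matrix over $\F_4$, in which the entry $1$ stands for a pair of opposite arcs. Its rank-width and its pivot-minors are defined through this matrix. The non-zero entries of a fundamental matrix over $\F_4$ are all $1$. We thus obtain the following.

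\begin{cor}
Corollary~\ref{oum} holds for loop-free directed graphs, with each edge of $H$ read as two opposite arcs. It holds for directed graphs with loops if pivot-minors are replaced by loop-pivot-minors.
\end{cor}

\subsection{Delta-Matroids}

The non-singular principal submatrices of a $(\sigma,\epsilon)$-symmetric matrix form a delta-matroid, and the branch-width of a delta-matroid represented in this way is the least rank-width of a representation \cite{K}. Pivots correspond to twists, and a fundamental matrix of $G$ gives a twist of the cycle matroid of $G$. Theorems~\ref{grid} and~\ref{wqo} therefore give the following, where minors include twists.

\begin{cor}
Let $G$ be a planar graph. The delta-matroids representable over a fixed finite field that have no minor isomorphic to the cycle matroid of $G$ have bounded branch-width, and are well-quasi-ordered by minors.
\end{cor}

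Two questions remain. The first is whether outcome (i) of Theorem~\ref{wqo} always holds. This would contain the Graph Minor Theorem and its analogue for matroids over finite fields, and our results only show that a counterexample must eventually contain every planar graph. The second concerns the bound in Theorem~\ref{grid}. Our repeated use of Ramsey's theorem makes it enormous, and we do not know whether it can be polynomial in the size of $G$.

\end{document}
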